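# Droplet Motion in Low-Temperature Lattice Models: Curvature Flow and the Lifshitz Law for the Two-Dimensional Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how droplets move in the two-dimensional nearest-neighbor Ising model under Glauber dynamics at a fixed low temperature. Lengths are scaled by $L$, times by $L^2$, and the external field is $\lambda/L$. We prove that the phase boundary converges to a forced anisotropic curvature flow, whose Green–Kubo mobility is continuous and strictly positive. At zero field this gives the Lifshitz law: a convex droplet of area $AL^2$ lives for a time $(cA+o(1))L^2$. In a positive field, a dilate of the Wulff shape separates droplets that vanish from droplets that grow at linear speed. The main tools are a Perron–Frobenius property of a Witten Laplacian for monotone spin dynamics, and a maximum principle that turns equilibrium fluctuations into macroscopic motion.

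## 1. Introduction

A lattice system leaves a metastable phase by forming droplets of the stable one. Small droplets dissolve and large ones grow, so a theory of metastability has to say how a droplet moves.

The most precise answers concern the limit $\beta\to\infty$. There the pathwise approach [CGOV, NS], potential theory [BEGK] and the resolvent approach [LMS] reduce the dynamics to jumps between local minima of the energy. Kim [Kim] organized these jumps, for any Metropolis dynamics on a finite space, into a hierarchy of limiting Markov chains. He computed the hierarchy for a strip of particles under Kawasaki dynamics, and asked how the strip moves when the lattice grows. In the related results on growing lattices [GL, KS], the temperature vanishes fast enough to make thermal excitations rare. At a fixed temperature an interface has a positive density of kinks and overhangs, and never rests in a local minimum. The hierarchy of jumps should then give way to a deterministic motion.

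For non-conservative dynamics, Lifshitz [Lif] predicted motion by curvature on the time scale $L^2$. Spohn [Sp] formulated the equation, with a Green–Kubo formula for the mobility. The same picture guides the theory of nucleation in a weak field by Schonmann and Shlosman [SS]. The equation has been derived at zero temperature [LST] and for Kac potentials [DOPT, KaS]. For the nearest-neighbor model at positive temperature, even the time scale has been hard to reach. The upper bound on the mixing time with plus boundary conditions was improved in [Mar, MT], became quasi-polynomial in [LMST], and recently became polynomial, with an unspecified exponent, in the work of Ganguly and Gheissari [GG]. That work still lists the curvature flow as a prediction.

In this article we prove the curvature flow, with or without a weak field, at every sufficiently low fixed temperature. We treat the heat-bath dynamics. The proof depends on monotonicity and does not apply to Kawasaki dynamics, and we do not reach the critical temperature.

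The first difficulty is that the interface is a non-gradient system. Varadhan's method [Var, KL] would require a sharp spectral gap, which is not available. We show instead that monotonicity makes a suitable Laplacian on one-forms a Schrödinger operator with a positivity improving semigroup. Its kernel is therefore at most one-dimensional. This is a discrete relative of the Helffer–Sjöstrand representation [HS, GOS] and of the Bochner identity in [BCDP]. An explicit current, built on the renewal structure of [DKS, CIV], shows that the kernel is not trivial and the mobility is positive.

The second difficulty is that a droplet is far from equilibrium. However, on the scale $\ell=(ML)^{2/3}$, curvature $1/L$ displaces an interface by $M\sqrt\ell$. For fixed $M$ this is an equilibrium fluctuation, and for large $M$ it dominates the noise. A similar choice of scale appears in Lebowitz and Rost [LR]. We obtain a local comparison principle that fails with small probability, and remove the failures by a Peierls argument. The last step follows the viscosity approach of Barles and Souganidis [BS].

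Section 2 states the results. Section 3 constructs the equilibrium interfaces, Section 4 the current, and Section 5 the mobility. Section 6 identifies the fluctuations, and Section 7 proves the maximum principle. The main theorems are proved in Section 8. Appendix A contains a regularity lemma used in Section 5.

## 2. Glauber Dynamics and Main Results

### Ising model

Consider spins $\sigma_z\in\{-1,1\}$, $z\in\mathbb Z^2$, with Hamiltonian
$$\mathbb H(\sigma)=-\sum_{z\sim z'}\sigma_z\sigma_{z'}-\mathsf h\sum_z\sigma_z .$$
At $\mathsf h=0$, let $\mu^\pm$ be the pure phases and $\pm m^*$ their magnetizations. Let $\tau(\mathbf n)$ be the surface tension, normalized so that an interface with normal $\mathbf n$ has weight $e^{-\tau(\mathbf n)}$ per unit length. The Wulff shape is $\mathcal W=\{w: w\cdot\mathbf n\le\tau(\mathbf n)\text{ for all unit }\mathbf n\}$. The *stiffness* $\mathfrak s(\mathbf n)$ is its radius of curvature at the point with normal $\mathbf n$.

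### Glauber dynamics

Each site has a rate-one Poisson clock with independent uniform marks. At a ring, the spin becomes $+1$ if the mark is below $(1+e^{-2\beta(S_z+\mathsf h)})^{-1}$, and $-1$ otherwise. Here $S_z$ is the sum of the neighboring spins. We write $c_z=(1+e^{2\beta\sigma_zS_z})^{-1}$ for the flip rate at zero field. Let $\sigma^\pm(t)$ be the processes started from the constant configurations $\pm1$.

Processes that use the same marks and field stay ordered. If two of them satisfy $\sigma_z(t)>\xi_z(t)$, then the same inequality held at a neighbor just before the last ring at $z$. Iterating gives a *backward path* along which $\sigma>\xi$.

### Main results

Fix $\lambda\in\mathbb R$ and a bounded open set $U\subset\mathbb R^2$. Take $\mathsf h=\lambda/L$, and let $\sigma(t)$ start from $+1$ on $LU$ and $-1$ elsewhere. The limiting motion is
$$V=\mathfrak m(\mathbf n)\{2\beta m^*\lambda-\mathfrak s(\mathbf n)\kappa\},\tag{2.1}$$
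where $V$ is the outward velocity of the plus region and $\kappa$ is its curvature. We use the level set formulation [CGG, Gi]. Let $u$ be the viscosity solution of
$$\partial_tu=\mathfrak m(\mathbf n)\{2\beta m^*\lambda|\nabla u|+\mathfrak s(\mathbf n)\,\mathbf n^\perp\!\cdot\nabla^2u\,\mathbf n^\perp\},\qquad \mathbf n=-\nabla u/|\nabla u|,\tag{2.2}$$
whose initial value is the truncated signed distance to $\partial U$, positive in $U$.

**Theorem 2.1** (Curvature flow). *There is $\beta_0$ such that, for each $\beta\ge\beta_0$, there is a continuous and strictly positive function $\mathfrak m$ with the following property. For all $\lambda$ and $U$, and all compact sets $\mathcal C^\pm\subset\{\pm u>0\}\subset\mathbb R^2\times[0,\infty)$,*
$$\lim_{L\to\infty}\mathbb P\big[\sigma_z(t)=\sigma^\pm_z(t)\text{ whenever }(z/L,t/L^2)\in\mathcal C^\pm\big]=1 .$$
*The mobility $\mathfrak m$ has the symmetries of the lattice, and is given by the Green–Kubo formula (5.3)–(5.4).*

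Thus, away from the moving curve, the droplet process coincides spin by spin with one of the two reference processes. Define the lifetime $\mathcal T_L=\inf\{t:\sigma(t)=\sigma^-(t)\}$.

**Theorem 2.2** (Lifshitz law). *Let $\beta\ge\beta_0$ and $\lambda=0$, and let $U$ be convex. Then, in probability,*
$$\frac{\mathcal T_L}{L^2}\longrightarrow\frac{|U|}{\int_{S^1}\mathfrak m(\mathbf n)\mathfrak s(\mathbf n)\,d\mathbf n}.$$

**Theorem 2.3** (Critical droplet). *Let $\beta\ge\beta_0$, $\lambda>0$ and $\mathcal W_c=\mathcal W/(2\beta m^*\lambda)$.*

1. *If $U\subset r\mathcal W_c$ with $r<1$, then $\mathbb P[\mathcal T_L\le CL^2]\to1$ for some $C$.*
2. *If $U\supset r\mathcal W_c$ with $r>1$, there is $c>0$ such that, for each $t$, with probability tending to one $\sigma(tL^2)=\sigma^+(tL^2)$ on $(1+ct)L\mathcal W_c$.*

**Notation 2.4.** From now on $\beta$ is large and fixed. Constants may depend on $\beta$ unless they are called absolute. A probability is *negligible* if it decays faster than every power of the scale parameter. We write $\sigma^D$ for $\sigma$ flipped on $D$, and $f_z$ for the translate of a function $f$ to the site $z$. Finally, $\nabla_zf$ is the value of $f$ with $\sigma_z=1$ minus its value with $\sigma_z=-1$.

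## 3. Equilibrium Interfaces

Sections 3–5 concern zero field.

### 3.1. Finite contours

Edges and vertices refer to the dual lattice. Let $\partial\sigma$ be the set of edges that separate opposite spins. Its connected components are the *contours*.

For a set $R$ of vertices, let $Q^R$ be the infinite-volume law of a family $\Gamma$ of disjoint finite contours that avoid $R$, each contour $\alpha$ having weight $e^{-2\beta|\alpha|}$. Let $\eta_\Gamma$ be obtained from $+1$ by flipping the inside of each contour. Under $Q^\emptyset$ it has law $\mu^+$.

The cluster expansion [FV, Chapter 5] gives a function $J$ of finite connected vertex sets, invariant under the lattice symmetries, with $|J(A)|\le e^{-\beta|A|}$ and
$$Q^R[\Gamma\text{ avoids }S]=\exp\Big(-\sum_{A\cap S\ne\emptyset,\ A\cap R=\emptyset}J(A)\Big)\ge e^{-|S|}\tag{3.1}$$
for finite $S$. Given this event, $\Gamma$ has law $Q^{R\cup S}$. If $\alpha$ avoids $R$, then $Q^R[\alpha\in\Gamma]=e^{-2\beta|\alpha|}Q^R[\Gamma\text{ avoids }\alpha]$. Moreover, if $R$ and $R'$ agree within distance $r$ of a finite set $S$ of sites, then the two laws of $\eta_\Gamma|_S$ differ in total variation by at most
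$$C|S|e^{-r}.\tag{3.2}$$
Correlations under $Q^R$ decay exponentially, uniformly in $R$, and its tail field is trivial.

### 3.2. Renewal structure

Give a vertex $(v_1,v_2)$ the coordinates $y=v_1+v_2$ and $x=v_1-v_2$, and do the same for the centers of sites. We call $y$ the *level*. Every edge joins consecutive levels, and the sites of one level are spaced by $2$ in $x$.

An *interface* is a connected graph $\gamma$ with even degrees and a finite odd number of edges between any two consecutive levels. Let $\zeta=\zeta_\gamma$ be the configuration with $\partial\zeta=\gamma$ that equals $+1$ as $x\to-\infty$.

We use the positive expansion of [DKS]. Let $n(A,\gamma)$ be the number of edges of $\gamma$ that meet $A$. Put
$$J_\gamma(A)=n(A,\gamma)e^{-\beta|A|}-J(A)\mathbf 1\{n(A,\gamma)>0\},\qquad \beta'=2\beta+\sum_{A\text{ meets }e}e^{-\beta|A|},$$
where $e$ is any edge. Then $0\le e^{J_\gamma(A)}-1\le e^{-\beta|A|/2}$. As an identity for ratios under finite changes of $\gamma$,
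$$\exp\Big(-2\beta|\gamma|-\sum_{A\cap\gamma\ne\emptyset}J(A)\Big)=e^{-\beta'|\gamma|}\sum_{\mathcal A}\prod_{A\in\mathcal A}\big(e^{J_\gamma(A)}-1\big).\tag{3.3}$$
The sets in $\mathcal A$ are called *decorations*.

**Definition 3.1** (Pieces). A vertex of $\gamma$ is a *cut* if it is the only one on its level and no decoration meets that level. A *piece* $\mathfrak a$ is the part of a decorated interface between consecutive cuts, up to translation. It has $|\mathfrak a|$ edges and an increment $v(\mathfrak a)$, with coordinates $y(\mathfrak a)\ge1$ and $x(\mathfrak a)$. Put
$$\|\mathfrak a\|=\tfrac12\big(|\mathfrak a|-y(\mathfrak a)\big)+\sum_A|A|,\qquad p(\mathfrak a)=e^{-\beta'|\mathfrak a|+t\cdot v(\mathfrak a)}\prod_A\big(e^{J_\gamma(A)}-1\big),$$
where $A$ runs over its decorations and $t\in\mathbb R^2$.

**Lemma 3.2.** *We have $|\mathfrak a|\le1+4\|\mathfrak a\|$, and at most $C^{n+1}$ pieces have $\|\mathfrak a\|=n$, with $C$ absolute. For each $\theta\in[-1,0]$ there is $t$, continuous in $\theta$, such that $p$ is a probability, $E_p[x]=\theta E_p[y]$, and $p(\mathfrak a)\le e^{-\beta\|\mathfrak a\|/2}$.*

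*Proof.* An Euler trail of the piece makes $B=(|\mathfrak a|-y(\mathfrak a))/2$ steps to the left or down. Each inner level meets a decoration or contains two vertices. In the second case an adjacent gap between levels is crossed at least three times. Hence $y(\mathfrak a)-1\le2B+\sum|A|$. This gives the first claim, and the second is the usual count of connected sets.

Let $C_1$ be a large absolute constant. If $t_1,t_2\in[-C_1-1,\beta']$, each forward step has weight at most $1$ and each backward step at most $e^{-\beta}$. This gives the bound on $p$.

The two pieces with $\|\mathfrak a\|=0$ are single edges, of weights $e^{t_1-\beta'}$ and $e^{t_2-\beta'}$. So for each value of $t_2-t_1$ in $[0,\beta'+C_1]$ there is a unique $t_2\in(\beta'-1,\beta')$ with $\sum p=1$. These points form a strictly convex analytic arc, along which $\theta=E_p[x]/E_p[y]$ is strictly monotone.

At $t_1=t_2$ we have $\theta=0$ by symmetry. At the other end $t_1\le-C_1$. There the pieces with $v_1>0$ contribute at most $Ce^{t_1-\beta'}$ to $E_p[v_1]$. The piece "up, up, left, up, up" contributes at most $-e^{-t_1-\beta'-4}$. Thus $E_p[v_1]<0$, which means $\theta<-1$. ∎

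Write
$$\bar y=E_p[y],\qquad d(\mathfrak a)=x(\mathfrak a)-\theta y(\mathfrak a),\qquad \chi=E_p[d^2]/\bar y>0 .$$
The arc just constructed is part of $\partial\mathcal W$. This is the standard Ornstein–Zernike identification [DKS, CIV]: the tilted generating function of open contours starts to diverge exactly when $\sum p=1$. Differentiating $\sum p=1$ twice shows that, for the normal $\mathbf n$ of the line $x=\theta y$,
$$\mathfrak s(\mathbf n)=\sqrt2\,(1+\theta^2)^{3/2}/\chi .\tag{3.4}$$

Concatenate independent pieces of law $p$, and make the sequence stationary in the level by the usual size-biasing. Distribute its position by counting measure over the translations $x\mapsto x+2k$. Then sample $\Gamma$ from $Q^\gamma$ and put $\sigma=\zeta_\gamma\eta_\Gamma$. This defines a translation invariant, $\sigma$-finite measure $\Pi=\Pi_\theta$. The interface is the unique infinite contour of $\sigma$. A given vertex is a cut with measure $1/\bar y$, and then the pieces on both sides of it are independent with law $p$.

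**Lemma 3.3.** *For finite $D$, the map $\sigma\mapsto\sigma^D$ changes $\Pi$ by the Boltzmann factor $e^{-2\beta(|\partial\sigma^D|-|\partial\sigma|)}$. A set invariant under flips and translations is null or has null complement.*

*Proof.* Two decorated interfaces that differ in a bounded region share a cut on either side of it. Between two given cuts the factor $e^{t\cdot v}$ is constant. So the decorated law is Gibbsian for the weights on the right of (3.3). Consequently, given $\gamma$, each $A$ is a decoration independently with probability $1-e^{-J_\gamma(A)}$, and the law of $\gamma$ is Gibbsian for the left side of (3.3).

Now flip one site. Let $R$ consist of its four corners, the vertices of $\gamma$, and the vertices of the finite contours through these corners. By (3.1), $\gamma$ together with these contours has weight $\exp(-2\beta\cdot\text{length}-\sum_{A\cap R\neq\emptyset}J(A))$, and the other contours have law $Q^R$. The flip does not change $R$, which proves the first claim.

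A flip invariant set has $Q^\gamma$-probability zero or one, by tail triviality. If it is also translation invariant, this probability is a shift invariant function of the pieces, hence constant. ∎

### 3.3. Local functions

Define the height and the area gradient by
$$H_y=\sum_{z:\,y(z)=y}\big(\zeta_z-\operatorname{sgn}(\theta y-x(z))\big),\qquad \mathsf a=\sum_z\nabla_0\zeta_z .$$
Let $\mathsf r_y$ be $4$ plus the number of edges in the pieces that meet levels $y-1,y,y+1$ and in the finite contours within distance $2$ of those pieces. By Lemma 3.2 and the Peierls bound, $\mathsf r_y$ has an exponential tail, uniformly in $\theta$. We use three facts.

- The vertices of $\gamma$ on level $y$ are within $C\mathsf r_y$ of $x=\theta y+H_y$.
- At most $C\mathsf r_y$ sites of level $y$ touch $\gamma$, and flipping any other site of that level leaves $\gamma$ unchanged.
- A flip on level $y$ changes $\gamma$ and $\zeta$ only within distance $\mathsf r_y$. Indeed, the parts of $\gamma$ beyond the neighboring cuts remain connected and infinite.

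A function is *local* if it depends only on the spins and the edges of $\gamma$ in a box, and vanishes unless $\gamma$ meets that box. Put $|f|_\theta=\Pi_\theta[|f|]+\Pi_\theta[f^2]^{1/2}$. For local $f$, the facts above give
$$|\nabla_zf|_\theta\le Ce^{-c|z|}.\tag{3.5}$$

A family $(f^\theta)$ is *quasi-local* if for every $\theta$ and $\epsilon>0$ there is a local $f$ with $|f^{\theta'}-f|_{\theta'}\le\epsilon$ for all $\theta'$ near $\theta$. By the same facts, $\mathsf a$ is quasi-local, and the class is stable under translations and finite flips. It is also stable under uniformly summable series. By (3.2) and the continuity of $p$, both $\Pi_\theta[f^\theta]$ and $\Pi_\theta[(f^\theta)^2]$ are continuous in $\theta$.

A *form* is a function that does not depend on $\sigma_0$. Let $\mathcal H$ be the Hilbert space of forms with inner product
$$\langle\psi,\omega\rangle=\tfrac12\Pi[c_0\psi\omega].$$
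The local forms constitute a dense subspace $\mathscr D$. For local $g$, put $\nabla\Sigma g=\sum_z\nabla_0g_z$. This is a quasi-local form by (3.5).

## 4. Exchange Current

Exchanging two consecutive pieces preserves $\Pi$ and moves area. We realize this operation by spin flips, with a square integrable current.

Suppose the word $\mathfrak w=\mathfrak a\mathfrak b$ starts at the cut $v$. Let $\gamma'$ be the interface after the exchange, and let $S$ be the set of vertices of $\mathfrak{ab}$ and $\mathfrak{ba}$. For bounded $g$, define
$$\mathsf T_vg=Q^\gamma[g(\zeta_\gamma\eta_\Gamma)]-\tfrac12Q^{\gamma\cup S}\big[g(\zeta_\gamma\eta_\Gamma)+g(\zeta_{\gamma'}\eta_\Gamma)\big],\qquad \Delta_v=\frac{d(\mathfrak a)-d(\mathfrak b)}{\bar y}.$$
Put $\Delta_v=0$ if $v$ is not a cut. Under the exchange, $\Delta_v$ is antisymmetric and the second term of $\mathsf T_vg$ is symmetric. Hence
$$\Pi[\Delta_vg]=\Pi[\Delta_v\mathsf T_vg].\tag{4.1}$$

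**Lemma 4.1.** *If $\mathfrak w$ starts at the origin, then*
$$\mathsf T_0g=\sum_jQ^\gamma\big[f^j\,(\nabla_{z^j}g)(\sigma^{D^j})\big].$$
*The site $z^j$ and the finite set $D^j$ are deterministic and lie within a distance $r^j$ of the origin. Each $f^j$ is a uniform limit of functions of the spins and of $\gamma$ in a box, and does not depend on $\theta$. There are numbers $N^j$ such that $|\partial\sigma^{D^j}|-|\partial\sigma|\le N^j$ on $\{f^j\neq0\}$, and*
$$\sum_je^{\beta N^j+r^j}\|f^j\|_\infty\le e^{C_0|\mathfrak w|},\qquad C_0\text{ absolute}.$$

*Proof.* We start with an observation on lattice walks. Transposing two consecutive steps preserves the number of steps. It changes the set of edges used an odd number of times by the boundary of at most one site.

An Euler trail of $\mathfrak{ba}$ is a permutation of one of $\mathfrak{ab}$. So $\zeta_\gamma\eta_\Gamma$ is joined to $\zeta_{\gamma'}\eta_\Gamma$ by at most $|\mathfrak w|^2$ flips, during which $|\partial\sigma|$ never exceeds its initial value. Together with (3.1), this expands $Q^{\gamma\cup S}[g(\zeta_\gamma\eta_\Gamma)-g(\zeta_{\gamma'}\eta_\Gamma)]$ as required, with $N^j=0$.

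Similarly, sort the steps of a finite contour $\alpha$ until they cancel. This shows that $\alpha$ can be created by at most $|\alpha|^2$ flips, with $|\partial\sigma|$ raised by at most $|\alpha|$ throughout.

It remains to expand $Q^\gamma g-Q^{\gamma\cup S}g$, where $g$ is regarded as a function of $\Gamma$. Add the vertices of $S$ one at a time. Conditioning on the contour through a vertex $v\notin R$ gives
$$Q^Rg-Q^{R\cup v}g=\sum_{\alpha\ni v}Q^R[\alpha\in\Gamma]\Big\{Q^{R\cup\alpha}\big[g(\Gamma\cup\alpha)-g(\Gamma)\big]-\big(Q^{R\cup v}g-Q^{R\cup\alpha}g\big)\Big\}.$$
The last difference is a sum of at most $|\alpha|$ differences of the kind on the left. Since $\sum_{\alpha\ni v}|\alpha|e^{-2\beta|\alpha|}<1/2$, we may iterate.

The result is a sum over chains $\alpha_1,\dots,\alpha_k$, in which $\alpha_1$ meets $S$ and each contour meets the previous one at a specified vertex. There are at most $|S|C^N$ chains of total length $N$. Each carries a coefficient of size at most $e^{-2\beta N}$ and a factor $Q^{\gamma\cup S'}[g(\Gamma\cup\alpha_k)-g(\Gamma)]$, with $|S'|\le|S|+N$.

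Write $Q^{\gamma\cup S'}$ as a conditioning of $Q^\gamma$, and create $\alpha_k$ by flips. This gives at most $N^2$ terms per chain, with
$$\|f^j\|_\infty\le e^{|S|+N-2\beta N},\qquad N^j\le N,\qquad r^j\le C(|\mathfrak w|+N).$$
The stated bound follows. The approximation property of $f^j$ follows from (3.1). ∎

**Proposition 4.2.** *There is a quasi-local form $\mathsf j$ such that, for local $g$,*
$$\sum_z\tfrac12\Pi[c_z\mathsf j_z\nabla_zg]=\sum_v\Pi[\Delta_v\mathsf T_vg].\tag{4.2}$$
*It satisfies $\langle\mathsf j,\mathsf a\rangle=\chi$ and $\langle\mathsf j,\nabla\Sigma g\rangle=0$.*

*Proof.* Insert Lemma 4.1 into the right side of (4.2). Let $\pi_{\mathfrak w}$ be the conditional probability, given $\gamma$, that $\mathfrak w$ starts at the origin. It is quasi-local, because the decorations are conditionally independent.

In the term $(\mathfrak w,j)$, change variables to $\sigma^{D^j}$, translate $z^j$ to the origin, and average over the spin there. This produces a quasi-local form. By Lemma 3.3, its norm $|\cdot|_\theta$ is at most
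$$C|\mathfrak w|\,\|f^j\|_\infty\,e^{\beta N^j}\sqrt{p(\mathfrak a)p(\mathfrak b)}.\tag{4.3}$$
By Lemmas 3.2 and 4.1, these bounds are summable uniformly in $\theta$. Let $\mathsf j$ be the sum of the forms.

Apply Lemma 4.1 to $\sum_{|z|\le n}\zeta_z$ and let $n\to\infty$. This function depends only on $\gamma$. The exchange decreases $\sum_z\zeta_z$ by the signed area of a parallelogram in the $(y,x)$-plane, namely $d(\mathfrak a)y(\mathfrak b)-d(\mathfrak b)y(\mathfrak a)$. Since $E_p[d]=0$,
$$\langle\mathsf j,\mathsf a\rangle=\frac1{2\bar y^2}E_{p\otimes p}\big[(d(\mathfrak a)-d(\mathfrak b))(d(\mathfrak a)y(\mathfrak b)-d(\mathfrak b)y(\mathfrak a))\big]=\chi .$$

Finally, $\langle\mathsf j,\nabla\Sigma g\rangle$ is the left side of (4.2). By (4.1) it equals $\lim_n\Pi[g\sum_{|y(v)|\le n}\Delta_v]$. The sum telescopes to the values of $d$ on two pieces that start near the levels $\pm n$. These are centered and asymptotically independent of $g$, so the limit is zero. ∎

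## 5. Witten Laplacian and Mobility

### 5.1. A Liouville theorem

For $z\ne0$, let $\rho_{st}$ be the Boltzmann weight times $c_0c_z$, evaluated at $(\sigma_0,\sigma_z)=(s,t)$ with the other spins fixed. Let $w_{0z}(\sigma)$ be $\max(\rho_{++},\rho_{--})$ divided by the Boltzmann weight of $\sigma$. It is bounded above and below. Put
$$k_{0z}=\sigma_0\sigma_z(w_{0z}-c_0c_z).$$

By detailed balance, $\rho_{+-}/\rho_{--}$ is the ratio of the rates at which $\sigma_z$ flips up when $\sigma_0=1$ and when $\sigma_0=-1$. The other three ratios of an opposite pair to an equal pair have the same meaning. Monotonicity of the rates therefore gives $k_{0z}\ge0$. Moreover, $k_{0z}=0$ if $|z|>1$, and $k_{0z}>0$ if $|z|=1$ and $\sigma_0\neq\sigma_z$.

For $\psi\in\mathscr D$, define
$$\mathbf C\psi=\sum_{z\ne0}\sigma_z\frac{w_{0z}}{c_0}(\nabla_z\psi-\nabla_0\psi_z),\qquad \mathbf W\psi=\nabla\Sigma(\sigma_0c_0\psi)+\mathbf C\psi .$$
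These are quasi-local forms by (3.5). The measure $w_{0z}\Pi$ is invariant under flips at $0$ and at $z$. So, for $\omega\in\mathcal H$,
$$\langle\mathbf C\psi,\omega\rangle=\tfrac18\sum_{z\ne0}\Pi\big[w_{0z}(\nabla_z\psi-\nabla_0\psi_z)(\nabla_z\omega-\nabla_0\omega_z)\big].\tag{5.1}$$
In particular, $\mathbf C\psi$ is orthogonal to $\mathsf a$ and to every $\nabla\Sigma g$.

**Lemma 5.1.** *For $\psi\in\mathscr D$ and $\omega\in\mathcal H$, we have $\langle\mathbf W\psi,\psi\rangle\ge0$ and*
$$\langle\mathbf W\psi,\omega\rangle=\tfrac14\sum_{z\ne0}\Pi[w_{0z}\nabla_z\psi\nabla_z\omega]+\tfrac12\sum_{|z|=1}\Pi[k_{0z}(\psi_z-\psi)(\omega_z-\omega)]+\Pi[\mathsf V\psi\omega],\tag{5.2}$$
*where $\mathsf V=c_0^2-\sum_{|z|=1}k_{0z}$.*

*Proof.* With $g=\sigma_0c_0\psi$, detailed balance gives
$$\langle\nabla\Sigma g,\omega\rangle=\sum_z\Pi[\sigma_0\sigma_zc_0c_z\psi_z\omega].$$
For $\omega=\psi$ this is the sum of the summable, positive definite function $z\mapsto\Pi[gg_z]$, so it is nonnegative. By (5.1), so is $\langle\mathbf C\psi,\psi\rangle$. Next,
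$$\langle\mathbf C\psi,\omega\rangle=\tfrac14\sum_{z\neq0}\Pi[w_{0z}\nabla_z\psi\nabla_z\omega]-\sum_{z\neq0}\Pi[\sigma_0\sigma_zw_{0z}\psi_z\omega].$$
Adding the two displays leaves the cross terms $-\sum_{|z|=1}\Pi[k_{0z}\psi_z\omega]$. Translation invariance then gives (5.2). ∎

Let $\mathcal Q$ be the closure of the quadratic form (5.2) on $\mathscr D$. Call $\omega\in\mathcal H$ *harmonic* if it is orthogonal to $\mathbf W\mathscr D$. The next lemma is proved in Appendix A.

**Lemma 5.2.** *Every harmonic form belongs to the domain of $\mathcal Q$.*

**Theorem 5.3.** *The space of harmonic forms has dimension at most one.*

*Proof.* By (5.2), $\mathcal Q$ is a Dirichlet form plus a bounded potential. Its jumps are all spin flips, and the unit translations along bonds with opposite spins. A set invariant under these jumps is invariant under all flips, and hence under all translations. By Lemma 3.3, the Dirichlet form is irreducible.

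The semigroup of $\mathcal Q$ is therefore positivity improving, and the bottom of its spectrum is at most a simple eigenvalue [RS, Theorems XIII.44–45]. By Lemmas 5.1 and 5.2, $\mathcal Q\ge0$ and harmonic forms lie in its kernel. ∎

### 5.2. Green–Kubo formula

Define
$$\mathsf m(\theta)=\inf_{g\text{ local}}\|\mathsf a-\nabla\Sigma g\|^2,\qquad \mathsf D(\theta)=\mathsf m(\theta)/\chi .\tag{5.3}$$
For the normal $\mathbf n$ of the line $x=\theta y$, put
$$\mathfrak m(\mathbf n)=\frac{\mathsf m(\theta)}{2\sqrt{2(1+\theta^2)}}.\tag{5.4}$$
These normals fill a closed octant. We extend $\mathfrak m$ by the lattice symmetries. By (3.4), for a region $\{x<B(y,t)\}$ with $\partial_yB=\theta$, the law (2.1) reads
$$\partial_tB=\mathsf D(\theta)\,\partial_y^2B+\beta m^*\mathsf m(\theta)\lambda .\tag{5.5}$$

**Proposition 5.4.** *The function $\mathsf m$ is continuous and strictly positive. For every $\theta$ and $\epsilon>0$ there is $\psi\in\mathscr D$ such that*
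$$\mathsf e=\mathsf a-\mathsf D(\theta)\,\mathsf j-\mathbf W\psi$$
*has norm less than $\epsilon$. This remains true when $\Pi$ and $\mathsf j$ are taken at any slope close to $\theta$.*

*Proof.* Let $\mathsf a^\perp$ be the projection of $\mathsf a$ onto the orthogonal complement of the forms $\nabla\Sigma g$, so that $\mathsf m=\|\mathsf a^\perp\|^2$. Proposition 4.2 gives $\langle\mathsf j,\mathsf a^\perp\rangle=\chi$. Hence $\mathsf m\ge\chi^2/\|\mathsf j\|^2>0$.

By (5.1), $\mathsf a^\perp$ is harmonic, and by Theorem 5.3 it spans the harmonic forms. Since $\langle\mathsf a-\mathsf D\mathsf j,\mathsf a^\perp\rangle=\mathsf m-\mathsf D\chi=0$, the form $\mathsf a-\mathsf D\mathsf j$ lies in the closure of $\mathbf W\mathscr D$.

The estimate extends to nearby slopes $\theta'$ because $\mathsf e$ is quasi-local. Pairing $\mathsf e$ with $\mathsf a^\perp$ at slope $\theta'$ gives $|\mathsf m(\theta')-\mathsf D(\theta)\chi(\theta')|\le C\epsilon$. This proves continuity. ∎

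## 6. Equilibrium Fluctuations

Fix $K>0$ and $b\in C_c(\mathbb R)$. Let $\ell\to\infty$ and $\theta_\ell\to\theta$. All equilibrium objects are taken at slope $\theta_\ell$, except that $\mathsf D$ and $\mathsf m$ are evaluated at $\theta$. We omit integer parts. Put
$$\Lambda=\{|y|\le K\ell,\ |x|\le\ell^2\},\qquad \mathsf H_\ell(Y)=\ell^{-1/2}H_{\ell Y}.$$

Consider the least $x$ at which level $-K\ell-2$ is reached by an infinite path of $\partial\sigma$ that stays at or below this level. It depends only on spins outside $\Lambda$, and each of its values has $\Pi$-measure one. Let $\mathbf P$ be $\Pi$ restricted to one value, chosen so that $\mathsf H_\ell(-K)$ converges to a number $x_*$.

Under $\mathbf P$, the profile $\mathsf H_\ell$ converges to a Brownian motion of variance $\chi$ started from $x_*$. For any $f\in L^1(\Pi)$, the $\mathbf P$-mean of the sum of $f_z$ over one level is $\Pi[f]$.

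Run the dynamics in $\Lambda$, with the outside frozen and with the field
$$\mathsf h_z=\ell^{-3/2}b_z,\qquad b_z=b\big(\ell^{-1/2}(x(z)-\theta_\ell y(z))\big).$$
Start it from the reversible law $\mathbf P^b\propto\exp(\beta\sum_{z\in\Lambda}\mathsf h_z\sigma_z)\,\mathbf P$. Only $O(\ell^{3/2})$ sites carry a field, so $c\mathbf P\le\mathbf P^b\le C\mathbf P$. Write $\mathsf H_\ell(Y,T)$ for the profile at time $\ell^2T$.

**Theorem 6.1.** *The processes $\mathsf H_\ell$ are tight for uniform convergence on $[-K,K]\times[0,3]$. Every limit point $\mathsf H$ is continuous, and is constant in time at $Y=\pm K$. Its initial law is equivalent to the Brownian law above, with bounded positive density. Moreover, $\mathsf H=\bar{\mathsf H}+Z$, where*
$$\partial_T\bar{\mathsf H}=\mathsf D\,\partial_Y^2\bar{\mathsf H}+\beta m^*\mathsf m\,b(\mathsf H),\qquad \partial_TZ=\mathsf D\,\partial_Y^2Z+\sqrt{2\mathsf m}\,\dot W .$$
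*Here $Z$ has zero initial and boundary values, and the white noise $\dot W$ is independent of $\mathsf H(\cdot,0)$.*

### 6.1. Static estimates

Fix $\varphi\in C_c^\infty(-K,K)$, and put $X_\varphi=\sum_y\varphi(y/\ell)H_y$. Write $\varphi f$ for the family $(\varphi(y(z)/\ell)f_z)_{z\in\Lambda}$.

For quasi-local $f$ we have a law of large numbers:
$$\frac1\ell\sum_{z\in\Lambda}b_z(\varphi f)_z-\Pi_\theta[f]\int\varphi\,b(\mathsf H_\ell)\,dY\longrightarrow0\quad\text{in }L^1(\mathbf P).\tag{6.1}$$
Indeed, for local $f$, the sums over single levels form a stationary sequence. Its covariances tend to zero uniformly in the slope, by the renewal structure and the decay of correlations under $Q^\gamma$. The general case follows by approximation. The same holds with $b=1$, and with $f^2$ in place of $f$.

If $F_z$ does not depend on $\sigma_z$, put $\nabla^*F=\sum_{z\in\Lambda}\sigma_zc_zF_z$. Then
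$$\mathbf E[g\,\nabla^*F]=\sum_{z\in\Lambda}\tfrac12\mathbf E[c_zF_z\nabla_zg],$$
and the zero-field generator is $-\nabla^*\nabla$. Below, $r$ and $R$ denote error terms, changing from line to line, with
$$\sum_{z\in\Lambda}\mathbf E\big[|r_z|+r_z^2\big]=o(\ell),\qquad \mathbf E|R|=o(\ell^{-1/2}).$$

**Lemma 6.2.** *Let $\psi\in\mathscr D$, $G=\nabla^*(\varphi\psi)$ and $\omega=\mathsf a-\nabla\Sigma(\sigma_0c_0\psi)$. Then:*

1. $\nabla(X_\varphi-G)=\varphi\omega+r$.
2. $\nabla^*(\varphi\,\mathbf C\psi+r)=0$.
3. $\nabla^*(\varphi\,\mathsf j+r)=-\ell^{-2}X_{\varphi''}+R$.

*Proof.* (1) The gradient at $z$ is a sum over sites $z'$ with weights $\varphi(y(z')/\ell)$. Its terms decay exponentially in $|z-z'|$, by Section 3.3. Replacing the weight by $\varphi(y(z)/\ell)$ costs a factor $C|z-z'|/\ell$.

(2) A pair $\{z,z'\}$ contributes one term to $(\mathbf C\psi)_z$ and one to $(\mathbf C\psi)_{z'}$. By the definition of $\mathbf C$, their contributions to $\nabla^*$ cancel pointwise. Give both terms the value of $\varphi$ at the midpoint, and drop the pairs not contained in $\Lambda$. The error is estimated as in (1).

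(3) Number the pieces after the first cut above level $-K\ell$. They are independent, and exchanging two of them preserves $\mathbf P$. Let $d_i$ be the value of $d$ on the $i$-th piece, and put
$$\varphi_i=\varphi(-K+i\bar y/\ell),\qquad V=\bar y^{-1}\sum_i\varphi_i(d_i-d_{i+1}).$$
Two summations by parts and the invariance principle give $\mathbf E|V+\ell^{-2}X_{\varphi''}|=o(\ell^{-1/2})$. As in (4.1), for bounded $g$,
$$\mathbf E[gV]=\bar y^{-1}\sum_i\varphi_i\,\mathbf E[(d_i-d_{i+1})\mathsf T_{v_i}g],$$
where $v_i$ is the first vertex of the $i$-th piece.

Expand by Lemma 4.1. Discard the terms with $r^j\ge\sqrt\ell$, and those with $v_i$ within $\sqrt\ell$ of $\Lambda^c$. They contribute a negligible multiple of $\|g\|_\infty$. What remains is $\mathbf E[g\nabla^*F]$, where $F$ is built like $\varphi\mathsf j$, but with weights $\varphi_i$ in place of $\varphi(y(z)/\ell)$.

We have $y(v_i)=-K\ell+i\bar y+O(\sqrt\ell)$ in $L^2$. So for each fixed $(\mathfrak w,j)$ the difference is an error of type $r$. The bound (4.3) allows us to sum these errors. ∎

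### 6.2. Proof of Theorem 6.1

*Tightness.* The renewal structure gives $\|H_y-H_{y'}\|_q\le C_q(1+|y-y'|)^{1/2}$ for every $q\ge2$. Let $F$ be the average of $H_y$ over $n$ consecutive levels. Section 3.3 gives
$$\Big\|\sum_z(\nabla_zF)^2\Big\|_q\le C_q/n,\qquad \mathbf E\sum_z|\nabla_zF|^q\le C_qn^{1-q}.$$
By reversibility, $F(t)-F(0)$ is half the difference of a forward and a backward martingale [LZ]. Rosenthal's inequality then yields $\|\sup_{t'\le t}|F(t')-F(0)|\|_q\le C_q\sqrt{t/n}$ for $t\ge1$. Taking $n=\sqrt t$ gives
$$\|H_y(t)-H_{y'}(t')\|_q\le C_q\big(1+|y-y'|+|t-t'|^{1/2}\big)^{1/2}.$$
Apply Kolmogorov's criterion on the integer grid, and use the case $n=t=1$ between grid times. This proves tightness and continuity of the limit points. The heights at levels $\pm(K\ell+\ell^{1/10})$ never change, outside a negligible event. This gives the boundary condition.

*Stationary law.* Given $\gamma$, the exponent defining $\mathbf P^b$ has vanishing variance. Away from $\gamma$ the spins have mean close to $\pm m^*$. So the limiting stationary law has density proportional to $\exp(\beta m^*\int\mathsf B(\mathsf H)\,dY)$ with respect to the Brownian law, where $\mathsf B'=b$. Gaussian integration by parts gives
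$$E\int\big(\mathsf D\,\mathsf H\varphi''+\beta m^*\mathsf m\,b(\mathsf H)\varphi\big)\,dY=0.\tag{6.2}$$

*Drift.* Fix $\epsilon$, and take $\psi$ and $\mathsf e$ from Proposition 5.4. In Lemma 6.2 we then have $\omega=\mathsf D\mathsf j+\mathbf C\psi+\mathsf e$. Therefore, for a suitable $r$,
$$\nabla^*\big(\nabla(X_\varphi-G)-\varphi\mathsf e-r\big)=-\mathsf D\ell^{-2}X_{\varphi''}+R .$$

Let $\nabla_b^*$ be defined with the rates in the field, so that the generator is $\mathcal L^b=-\nabla^*_b\nabla$. These rates equal $c_z+\ell^{-3/2}b_zc_z'+O(\ell^{-3})$, where $c'$ is a bounded function of finitely many spins. Applying (6.1) to $\nabla_b^*-\nabla^*$ gives
$$\mathcal L^b(X_\varphi-G)=\mathsf D\ell^{-2}X_{\varphi''}+\ell^{-1/2}\mathsf F_\epsilon\int\varphi\,b(\mathsf H_\ell)\,dY-\nabla_b^*(\varphi\mathsf e+r)+R.\tag{6.3}$$
The constant $\mathsf F_\epsilon=-\Pi_\theta[\sigma_0c'_0(\omega-\mathsf e)]$ does not depend on $b$ or $\varphi$.

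Integrate (6.3) up to time $\ell^2T$ and divide by $\ell^{3/2}$. The contribution of $R$ vanishes. So does that of $G$, since $\|G\|_2=O(\ell)$. The Kipnis–Varadhan inequality [KL, Appendix 1] states that
$$E\Big(\int_0^t\nabla_b^*F\,ds\Big)^2\le Ct\sum_z\mathbf E[F_z^2].$$
Hence the third term of (6.3) contributes at most $C\epsilon+o(1)$ in $L^2$.

Now take expectations and compare with (6.2), for one nonzero choice of $b,\varphi\ge0$. This shows that $\mathsf F_\epsilon\to\beta m^*\mathsf m$ as $\epsilon\to0$.

*Noise.* By (6.1), the bracket of the rescaled Dynkin martingale of $X_\varphi-G$ converges to $2\|\omega\|^2T\int\varphi^2$. The expected sum of the fourth powers of its jumps is $O(\ell^{-3})$. So it converges to a Brownian motion whose increments are independent of the past. Pairing $\mathsf e$ with $\omega$ gives $|\|\omega\|^2-\mathsf m|\le\epsilon\|\omega\|$.

Let $\epsilon\to0$. For every $\varphi$, the process
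$$\int(\mathsf H(T)-\mathsf H(0))\varphi\,dY-\int_0^T\!\!\int\big(\mathsf D\,\mathsf H\varphi''+\beta m^*\mathsf m\,b(\mathsf H)\varphi\big)\,dY\,dT'$$
is thus a Brownian motion of variance $2\mathsf m\int\varphi^2$ in the filtration of $\mathsf H$. These motions define $\dot W$, and subtracting $Z$ gives the equation for $\bar{\mathsf H}$. ∎

## 7. A Microscopic Maximum Principle

We return to the setting of Section 2, with the clocks extended to negative times. Put $s=\lfloor L^{1/100}\rfloor$. Outside a negligible event, backward paths in a region of polynomial size travel at most $s^2$ in time $s+2$, and at most $L^4$ in time $L^3$. We call this *finite speed*.

### 7.1. Pure phases

Let $\sigma^{\pm,k}$ be the process started from $\pm1$ at the integer time $k$.

**Lemma 7.1.** *Uniformly in $z$ and in $0\le k\le L^3$, the following hold outside a negligible event.*

1. *A process started at time $k$ from an independent sample of $\mu^\pm$ agrees with $\sigma^{\pm,k}$ at $z$ during $[k+s,k+s+1]$.*
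2. *We have $\sigma^{\pm,k}_z(t)=\sigma_z^\pm(t)$ for $k+s\le t\le L^3$.*

*Proof.* First take zero field. In a box of side $n$ with plus boundary conditions, the mixing time is at most $n^{C\log n}$ [LMST]. Choose $n=(\log L)^2$, and dominate $\sigma^{+,k}$ by the dynamics in such a box around $z$. By (3.2), the mean of $\sigma^{+,k}_z(k+s)$ exceeds $m^*$ by a negligible amount.

So, outside a negligible event, $\sigma^{+,k}$ agrees at $(z,k+s)$ with a stationary $\mu^+$ process. It then also agrees there with $\sigma^{+,k-1}$, which lies between the two if the stationary process starts at time $k-1$.

By finite speed, these events depend on a space-time region of volume $O(s^5)$. A mark matters only through its position relative to five distinct thresholds. The field changes the six corresponding probabilities by $O(1/L)$. On this region, the law of the updates with field thus has an $L^2$-bounded density with respect to the law without field. Hence the exceptional events remain negligible.

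A union bound over sites and finite speed extend both agreements to later times. Chaining over $k$ gives (2). The minus case is the same. ∎

### 7.2. Comparison with a smooth front

Call $(z,t)$ *active* if $\sigma_z(t)>\sigma_z^-(t)$. We identify it with the macroscopic point $(z/L,t/L^2)$. Every active point has a backward path of active points.

Let $O\subset\mathbb R^2$ be bounded and open, and let $0\le t_1<t_2$. Let $\phi$ be smooth on $\mathbb R^2\times\mathbb R$. Assume that on $\mathcal C=\bar O\times[t_1,t_2]$ we have $\nabla\phi\ne0$ and, with $\mathbf n=\nabla\phi/|\nabla\phi|$,
$$\partial_t\phi<\mathfrak m(\mathbf n)\{\mathfrak s(\mathbf n)\,\mathbf n^\perp\!\cdot\nabla^2\phi\,\mathbf n^\perp-2\beta m^*\lambda|\nabla\phi|\}.\tag{7.1}$$
This says that the sublevel sets of $\phi$ advance strictly faster than (2.1).

**Theorem 7.2.** *For each $\epsilon>0$, the following holds outside a negligible event. For every active $P\in\mathcal C$ there is an active $P'\in\mathcal C$, not later than $P$, with $\phi(P')\ge\phi(P)-\epsilon$, which lies at time $t_1$ or within $\epsilon$ of $\partial O$.*

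*Proof.* Let $M$ be a large constant, chosen last. Put
$$\ell=(ML)^{2/3},\qquad \Phi=(L/\ell)^2\phi ,$$
so that $\ell^2/L=M\sqrt\ell$. Map each microscopic point to $(z/\ell,t/\ell^2,\Phi)\in\mathbb R^4$, and tile $\mathbb R^4$ by cubes of side $\eta$. The nonempty preimages in $\mathcal C$ are the *cells*. Distances between cells are measured in $\mathbb R^4$.

**Step 1: the comparison profile.** Fix a point $P_0$ of a cell, with microscopic coordinates $(y_0,x_0,t_0)$. After a lattice symmetry, $\partial_x\phi>0$ at $P_0$, and the level line through $P_0$ is a graph $x=B(y,t)$ of slope $\theta\in[-1,0]$. Use the coordinates
$$Y=\frac{y-y_0}\ell,\qquad T=\frac{t-t_0}{\ell^2},\qquad X=\frac{x-x_0-\theta(y-y_0)}{M\sqrt\ell}.$$
On bounded sets, Taylor's formula gives
$$\Phi-\Phi(P_0)=\partial_x\phi\cdot\big(X-\mathsf p(Y,T)\big)+o(1),\qquad \mathsf p=\tfrac12(\partial_y^2B)Y^2+(\partial_tB)T.\tag{7.2}$$
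The derivatives are macroscopic and are taken at $P_0$. On the cell, $|X|,|Y|,|T|\le C\eta$.

By (5.5) and (7.1), there is $\delta>0$ such that $\partial_tB\ge\mathsf D\,\partial^2_yB+\beta m^*\mathsf m\lambda+\delta$ for all cells. Fix constants $\delta\gg\delta'\gg\eta'\gg\eta$, independent of $M$, and put
$$\mathsf q=\tfrac12(\partial_y^2B+\delta')Y^2+\{\mathsf D(\partial_y^2B+\delta')+\beta m^*\mathsf m\lambda\}T-\eta' .$$
This solves $\partial_T\mathsf q=\mathsf D\,\partial_Y^2\mathsf q+\beta m^*\mathsf m\lambda$. On the cell, $\mathsf q\le-3\eta'/4$. Moreover,
$$\mathsf q\ge\mathsf p+2\eta'\quad\text{on }\{|Y|=1,\ -1\le T\le\eta\}\cup\{|Y|\le1,\ T=-1\}.\tag{7.3}$$

Choose $A$ larger than $1+|\mathsf p|+|\mathsf q|$ on $\{|Y|\le2,\ |T|\le2\}$, for all cells. The *block* of the cell is $\{|Y|\le1,\ |T|\le1,\ |X|\le A\}$. The *doubled block* is defined by doubling these bounds.

**Step 2: good cells.** Attach to the cell a process $\xi$ as in Section 6, with slope $\theta$, run from $T=-2$ to $T=1$. It uses the true clocks and marks in the doubled block. Its other clocks and its initial state are independent of everything else.

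Take $x_*=M\mathsf q(-K,-2)$ and $b=\lambda M\,b_0(\cdot/M)$. Here $0\le b_0\le1$, and $b_0=1$ on a large interval that depends on $K$ and $A$. The field in the doubled block is then $\lambda/L$. Condition the initial state on
$$\sup_{|Y|\le K}|\mathsf H_\ell/M-\mathsf q(\cdot,-2)|<\eta'/20 .$$
By Theorem 6.1, this event has probability at least $c(M)>0$. Call the cell *good* if $|\mathsf H_\ell/M-\mathsf q|\le\eta'/4$ for $|Y|\le2$ and $-2\le T\le1$, and *bad* otherwise. We claim that, for a suitable $K$,
$$\lim_{M\to\infty}\limsup_{L\to\infty}\ \max_{\text{cells}}\ \mathbb P[\text{the cell is bad}]=0.\tag{7.4}$$

The parameters of the cells range over a compact set. So we may assume that they converge, and apply Theorem 6.1. The law of $Z$ does not depend on $M$ or on the conditioning. Hence $|Z|\le M\eta'/20$ with probability tending to one as $M\to\infty$.

On this event the maximum principle bounds $\mathsf H/M$, so $b_0(\mathsf H/M)=1$. Then $\bar{\mathsf H}/M-\mathsf q$ solves the homogeneous heat equation. It is initially at most $\eta'/20$ in absolute value, and its values at $\pm K$ are bounded independently of $K$. For large $K$ it is at most $\eta'/10$ in absolute value on $|Y|\le2$. This proves (7.4).

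We next compare $\xi$ with $\sigma^\pm$. The law of $\xi$ at any time is at most $C\mathbf P$. At distance $3s^2$ from its interface it is locally a pure phase, by (3.2). Apply Lemma 7.1 with $k=\lfloor t\rfloor-s$, together with finite speed and monotonicity. Outside one negligible event, we obtain for all good cells, at all points in or next to the block with $t\ge s+1$,
$$\xi\ge\sigma^-,\qquad \xi=\sigma^+\ \text{ if }X\le\mathsf q-\eta'/2,\qquad \xi=\sigma^-\ \text{ if }X\ge\mathsf q+\eta'/2.\tag{7.5}$$
Here we also used that the interface of $\xi$ stays within $\ell^{1/10}$ of the graph given by $H$. Indeed, a stationary chain with polynomial total rate avoids a negligible set for a polynomial time, outside a negligible event.

**Step 3: moving backward from an active point.** Let $P$ be active and farther than $\epsilon$ from $\partial O$.

Suppose its cell is good. By (7.5), $\sigma>\xi$ at $P$. Follow a backward path with $\sigma>\xi$ until it leaves the block. By (7.5), every point of this path is active and satisfies $X>\mathsf q-\eta'/2$. So the path leaves through $X=A$, $|Y|=1$ or $T=-1$. By (7.2) and (7.3), the exit point is an active point at which $\Phi$ is at least $\Phi(P)+\eta$.

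Suppose the cell is bad. Take an active point of the cell whose time is within one of the earliest possible, and follow its backward path for two units of time. By finite speed, we arrive at an active point with $\Phi\ge\Phi(P)-2\eta$. It is earlier than every active point of the cell.

In either case, we may first meet a time at most $t_1L^2+s+1$. We then follow an active path down to time $t_1L^2$ and stop. This last step lowers $\Phi$ by at most a constant.

**Step 4: Peierls argument.** Iterate Step 3 until it stops or comes within $\epsilon$ of $\partial O$. Time never increases, so no bad cell is used twice. Since $\Phi$ is bounded on $\mathcal C$, the iteration terminates. If it makes $n$ steps, of which $n'$ are bad, then $\Phi$ changes by at least $\eta(n-3n')-C$.

Consecutive cells are at bounded distance. Cells beyond a bounded distance have disjoint doubled blocks, so they are good or bad independently. Neither bound depends on $M$. Let $p_0$ bound the probability that a cell is bad. From a given cell, the probability that some path of $n$ steps contains $n/3$ distinct bad cells is at most $C^np_0^{n/C}$. By (7.4), this is at most $e^{-n}$ for large $M$.

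There are polynomially many cells. So, outside a negligible event, $n'<n/3$ whenever $n\ge(\log L)^2$. In all cases $\Phi$ decreases by at most $C(\log L)^2$. Hence $\phi$ decreases by $o(1)$. ∎

## 8. Proof of Theorems 2.1, 2.2 and 2.3

*Proof of Theorem 2.1.* Realize all the processes on one probability space. By the Borel–Cantelli lemma, almost surely Theorem 7.2 holds for large $L$ for each polynomial $\phi$, each disc or annulus $O$, and each $t_1,t_2,\epsilon$, all with rational data. Fix such a realization. Let $\mathcal K$ be the closed set of macroscopic limit points of active points as $L\to\infty$.

We first exclude sudden appearances. There is $C_2$ with the following property for $r\le1$. If, for large $L$, the closed disc of radius $r$ around a point $a$ has no active point at time $t_1$, then
$$\mathcal K\text{ misses the disc of radius }r/5\text{ around }a\text{ during }[t_1,t_1+r^2/C_2].\tag{8.1}$$
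We only need this for rational data. Take $\phi(w,t)=-|w-a|^2-C_2t/2$ on the annulus $r/8<|w-a|<r$. It satisfies (7.1) for large $C_2$. Apply Theorem 7.2 to the first active point within distance $r/4$ of $a$. The point $P'$ can only lie near the outer circle. The inequality $\phi(P')\ge\phi(P)-\epsilon$ then gives (8.1). In particular, the section of $\mathcal K$ at time zero lies in $\bar U$.

We claim that $\mathbf 1_{\mathcal K}$ is a viscosity subsolution of (2.2). Let $\mathbf 1_{\mathcal K}-f$ have a strict local maximum at a point $P_0=(a,t_0)$ with $t_0>0$, where $f$ is smooth. We may assume $P_0\in\mathcal K$. Then $f>f(P_0)$ at the other nearby points of $\mathcal K$.

Suppose $\nabla f(P_0)\neq0$ and the subsolution inequality fails. Then $\phi=-f$ satisfies (7.1) on a small cylinder around $P_0$. By approximation, Theorem 7.2 gives a point of $\mathcal K$ on the boundary of this cylinder with $f\le f(P_0)$. This is a contradiction.

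If $\nabla f(P_0)=0$, it suffices to consider the case $\nabla^2f(P_0)=0$ and to show that $\partial_tf(P_0)\le0$; see [BG] and [Gi, Section 2.2]. Otherwise, for small $r$, the set $\mathcal K$ misses the disc of radius $2r$ around $a$ at times near $t_0-r^2/(2C_2)$. By (8.1), $P_0\notin\mathcal K$, again a contradiction.

Equation (2.2) is geometric and degenerate parabolic, and its coefficients are continuous by Proposition 5.4. So continuous nondecreasing functions of $u$ are solutions. A bounded subsolution that starts below such a solution stays below it [CGG, GGIS]. Applying this to $\min\{1,(1+u/\epsilon)_+\}$ and letting $\epsilon\to0$ gives $\mathcal K\subset\{u\ge0\}$.

Hence $\mathcal C^-$ contains no active point for large $L$. The assertion for $\mathcal C^+$ follows by the same argument, after reversing all spins and the field. ∎

We record a consequence. Suppose that $u(\cdot,t)<0$ everywhere. Take a disc whose boundary lies in $\{u<0\}$ up to time $t$. With probability tending to one, there is no active point on this boundary up to time $t$, and none in the disc at time $t$. Every active point is joined to $LU$ by a backward path, so there is none outside the disc either. Therefore
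$$\mathbb P[\mathcal T_L\le tL^2]\to1.\tag{8.2}$$

*Proof of Theorem 2.2.* Let $D$ be smooth, positive and even. Under $V=-D(\mathbf n)\kappa$, a smooth strictly convex domain stays convex and shrinks to a point, and its area decreases at rate $\int D$ [Ga].

Choose such functions $D^-\le\mathfrak m\mathfrak s\le D^+$ close to $\mathfrak{ms}$, and such domains $U^-\Subset U\Subset U^+$ close to $U$. The flow of $U^+$ under $D^-$ is an outer barrier for (2.2), and the flow of $U^-$ under $D^+$ is an inner barrier. Put $t_*=|U|/\int\mathfrak{ms}$. It follows that $u(\cdot,t)<0$ everywhere for $t>t_*$, and that $\{u(\cdot,t)>0\}\neq\emptyset$ for $t<t_*$.

The upper bound now follows from (8.2). For $t<t_*$, Theorem 2.1 gives $\sigma=\sigma^+$ on a macroscopic disc at time $tL^2$. With probability tending to one, $\sigma^+\ne\sigma^-$ somewhere in this disc, because $\sigma^+$ dominates $\mu^+$ and $\sigma^-$ is dominated by $\mu^-$. This gives the lower bound. ∎

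*Proof of Theorem 2.3.* On $\partial(r\mathcal W_c)$, the right side of (2.1) equals $2\beta m^*\lambda\,\mathfrak m(\mathbf n)(1-1/r)$. Since $\mathfrak m$ is bounded below, for small $c>0$ the sets $(r-ct)\mathcal W_c$ form an outer barrier if $r<1$. Likewise, the sets $(r+ct)\mathcal W_c$ form an inner barrier if $r>1$. Now apply (8.2) and Theorem 2.1, respectively. ∎

## Appendix A. Proof of Lemma 5.2

Let $\mathcal D(\psi,\omega)$ denote the first sum in (5.2). The other two terms are bounded forms. So a harmonic $\omega$ satisfies
$$|\mathcal D(\psi,\omega)|\le C\|\omega\|\|\psi\|,\qquad\psi\in\mathscr D.\tag{A.1}$$

*Cutoff.* Let $B_n=[-n,n]^2$, fix a large $N$, and put $R=N^{10}$. Let $\varrho$ be the least $r$ such that $\gamma$ meets $\{|y|\le5N,\ |x|\le r\}$. Put $q=\min\{1,(2-\varrho/R)_+\}$. This function is local. It is invariant under flips in $B_{2N+3}$, because $\gamma$ meets a rectangle exactly when an infinite contour path leaves from its boundary.

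Let $N'\ge N$ be the least integer such that $\mathsf r_y\le N'+|y|/2$ for all $y$. Then $N'-N$ has an exponential tail. Only $CN'^2$ flips can change $\varrho$, each by at most $CN'^2$. They change $q$ only if $|H_0|\le2R+CN'^2$. Hence
$$\Pi\Big[\Big(\sum_z|\nabla_zq|\Big)^2\Big]\le CN^8/R\longrightarrow0 .\tag{A.2}$$

*Conditional expectations.* Let $\omega_n$ be the conditional expectation of $\omega$ under the finite measure $q\Pi$, given the spins in $B_n$. Write $\|\cdot\|_q$ for the norm in $L^2(q\Pi)$. By orthogonality of martingale increments, some $n\in[N,2N]$ satisfies
$$n\|\omega_{n+1}-\omega_{n-1}\|_q^2\le C\|\omega\|^2.\tag{A.3}$$
Let $\Theta$ be the truncation to $[-a,a]$. Put $v=\Theta(\omega_n)$ and $\psi=qv\in\mathscr D$. We split $\mathcal D(\psi,\omega)$ according to the site $z$.

- For $z\in B_{n-1}$, Lemma 3.3 shows that $\nabla_z$ commutes with the conditioning. The term equals $\frac14\Pi[qw_{0z}\nabla_zv\nabla_z\omega_n]$, which is at least $\frac14\Pi[qw_{0z}(\nabla_zv)^2]$.
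- For $z\in B_n\setminus B_{n-1}$, we may replace $\omega$ by $\omega_{n+1}$, and we have $\nabla_z\omega_{n-1}=0$. So the term is at most $C\|\omega_{n+1}-\omega_{n-1}\|_q^2$ in absolute value, and so is $\|\nabla_zv\|_q^2$.
- For $z\notin B_n$, we have $\nabla_z\psi=v\nabla_zq$. By (A.2), these sites contribute $o(1)$ in total, both to $\mathcal D(\psi,\omega)$ and to $\mathcal D(\psi,\psi)$.

Together with (A.1) and (A.3), this gives $\mathcal D(\psi,\psi)\le C\|\omega\|^2+o(1)$ as $N\to\infty$, with $C$ independent of $a$.

*Convergence.* We claim that $q\omega_n\to\omega$ in $L^2(\Pi)$. The map $\omega\mapsto q\omega_n$ is a contraction, so it suffices to check this for local $\omega$. In its box, $\gamma$ coincides with the union of the contours that reach $\partial B_N$, unless a finite contour of length at least $N/2$ meets the box. That exception has $q\Pi$-measure at most $CRe^{-cN}$. So $\omega$ is a function of the spins in $B_N$ up to a vanishing error, which proves the claim.

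Thus $\psi\to\Theta(\omega)$ with bounded energy. By lower semicontinuity, $\Theta(\omega)$ lies in the domain of $\mathcal Q$, with energy at most $C\|\omega\|^2$. Letting $a\to\infty$ proves the lemma. ∎
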